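\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym,amssymb}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\la}{{\lambda}}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1\,\,}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{On the fluctuations of the exclusion process with a fast bond}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a fast bond, of any strength, does not change the scaling limits of the totally asymmetric simple exclusion process. In the corresponding last-passage model, its largest effect on the passage times in a box of side $n$ has mean of exact order $n^{1/3}/\log n$. The proof uses local comparison with equilibrium to show that geodesics can be moved off a line, a little at every scale.
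\end{abstract}

\section{Introduction and results}

Janowsky and Lebowitz \cite{JL} asked what happens to the totally asymmetric simple exclusion process (TASEP) when the rate of one bond is changed from $1$ to $r$. Much is known for $r<1$. Basu, Sidoravicius and Sly \cite{BSS} proved that every slow bond lowers the maximal current. The passage times then fluctuate diffusively \cite{BSaS}, and Sarkar, Sly and Zhang \cite{SSZ} showed that the loss of current vanishes faster than any power of $1-r$.

A fast bond, $r>1$, leaves the maximal current at $1/4$, and the question is whether it changes the fluctuations. The exact formulas are no longer available, and the simple heuristics disagree. In last-passage terms, the fast bond reduces the weights on the diagonal. A geodesic of length $n$ visits the diagonal about $n^{1/3}$ times \cite{SSZ,GZ}, so its weight drops by an amount comparable with the Tracy--Widom fluctuations. This suggests a limit law that depends on $r$. Simulations by Ha, Timonen and den Nijs \cite{HTN} suggest instead a disturbance of the density that decays roughly like $x^{-2/3}$, which would correspond to an effect of order $n^{2/9}$. Renormalization arguments for a polymer near a columnar defect \cite{TL,HN} make the defect marginal, which points to logarithms. We prove that the effect has order $n^{1/3}/\log n$ for every $r>1$, so that the limit laws are those of the homogeneous process. To our knowledge, the limit law had not been identified for any $r>1$.

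Our starting point is the local comparison technique of Cator and Pimentel \cite{CP}: once exit points are controlled, the increments of a last-passage profile lie between those of two equilibrium profiles. Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS} observed that the two bounds usually coincide on a short interval. We show that this happens near interior points of all geodesics at once. An arbitrary geodesic can then be reproduced, with positive probability, by an equilibrium geodesic, whose surroundings are made of random walks. From \cite{BSS} we take the ideas of averaging over the position of the defect and of collecting small improvements from alternative paths on many scales. The new step is to show that the improvement on each scale is of the order of the square of the effect that is still left. This yields the quadratic flow predicted in \cite{TL,HN}, with no assumption that the defect is weak.

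The theorems are stated below. Section 2 contains the comparison argument and the equilibrium tools. The upper bound is proved in Section 3, the lower bound in Section 4, and the other two theorems in Section 5.

\subsection{Last-passage percolation with a weakened diagonal}

Attach independent exponential weights $\omega$ of mean one to the cells of $\Z^2$. For cells $u\le v$, let $T(u,v)$ be the largest sum of weights along an up-right path from $u$ to $v$. Given $\eps\in(0,1]$, define $T^\eps$ in the same way after multiplying the weights of the cells $(i,i)$ by $1-\eps$. Put
$$D_n:=\max\left\{T(u,v)-T^\eps(u,v)\,:\,u\le v\mbox{ in }[1,n]^2\right\}.$$

\begin{thm}\label{thm:upper}
There is a constant $C$ such that, for all $\eps\in(0,1]$ and $n\ge1$,
$$\E D_n\le \frac{C\,n^{1/3}}{\eps^{-1}+\log n}\,.$$
\end{thm}

Thus $T^\eps$ inherits the scaling limits of $T$, even if the diagonal weights are erased. By \cite{J}, $2^{-4/3}n^{-1/3}(T^\eps((1,1),(n,n))-4n)$ converges to the GUE Tracy--Widom law. By \cite{DV}, the rescaled field $T^\eps$ converges to the directed landscape. The rate in Theorem \ref{thm:upper} cannot be improved.

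\begin{thm}\label{thm:lower}
There is a constant $c>0$ such that, for all $\eps\in(0,1]$ and $n\ge1$,
$$\E D_n\ge \frac{c\,n^{1/3}}{\eps^{-1}+\log n}\,.$$
\end{thm}

Behind Theorem \ref{thm:upper} is a property of the unperturbed model: a bounded number of visits to the diagonal is enough to come within $\eta n^{1/3}$ of the optimum, for any fixed $\eta>0$. Let $T^{(k)}(u,v)$ be the maximum over the paths that contain at most $k$ diagonal cells.

\begin{thm}\label{thm:visits}
There is a constant $C$ such that, for all $k\ge2$ and $n\ge1$,
$$\E\max\left\{T(u,v)-T^{(k)}(u,v)\,:\,u\le v\mbox{ in }[1,n]^2\right\}\le\frac{C\,n^{1/3}}{\log k}\,.$$
\end{thm}

\subsection{The exclusion process with a fast bond}

Consider TASEP on $\Z$ with rate $r>1$ on the bond $(0,1)$ and rate $1$ elsewhere. Let $N^r(x,t)$ count the jumps across $(x,x+1)$ up to time $t$, and let $N(x,t)$ be the same count for $r=1$. We couple the two processes in the usual way. The weights on the diagonal $i-j=x$ serve as the successive waiting times at the bond $(x,x+1)$, and $\eps=1-1/r$.

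\begin{thm}\label{thm:tasep}
With probability at least $1-Ce^{-ct}$, simultaneously for all initial configurations, all $x\in\Z$ and all $s\le t$,
$$N(x,s)\le N^r(x,s)\le N(x,s+D_{\lceil t\rceil})\,.$$
In particular, for the step initial configuration and every $r>1$, the variable $2^{4/3}t^{-1/3}\left(t/4-N^r(0,t)\right)$ converges in distribution to the GUE Tracy--Widom law.
\end{thm}

\begin{rem}
Theorem \ref{thm:lower} concerns the maximum over endpoints. We do not prove a lower bound for a prescribed pair of endpoints, and we do not determine the stationary density profile simulated in \cite{HTN}.
\end{rem}

\section{Local comparison and equilibrium geodesics}

The positive constants $c,C$ may change from line to line. A variable has \emph{bounded moments} if its $L^p$ norm is at most a constant $C_p$ for every $p<\infty$.

Let $[x]_t$ denote the edge between the cells $(x+t,t)$ and $(x+t,t+1)$. We call $x$ its position and $t$ its time. A path $\pi$ from $[x]_s$ to $[y]_t$ is an up-right path from the cell $(x+s,s+1)$ to the cell $(y+t,t)$, and $\pi_v$ is its position at time $v$. Its \emph{weight} is the sum of its $\omega$'s minus $4(t-s)+2(y-x)$. Weights add under concatenation. The largest weight is $L([x]_s,[y]_t)$, and an almost surely unique geodesic attains it. If there is no path, $L=-\infty$. A path visits diagonal $a$, meaning the set $\{i-j=a\}$, in row $v$ if and only if $\pi_{v-1}-1\le a\le\pi_v$.

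Exchanging the ends of two crossing paths gives, for $x\le x'$ and $y\le y'$,
\begin{equation}\label{cross}
L([x]_s,[y]_t)+L([x']_s,[y']_t)\ge L([x]_s,[y']_t)+L([x']_s,[y]_t)\,.
\end{equation}
The model is invariant under the \emph{rotation} $[x]_t\mapsto[-x]_{-t}$.

We use the following facts on the Busemann functions, centred like $L$; see \cite{S,FS}. For $|\alpha|\le1/2$ there is a function $h^\alpha$, defined up to an additive constant, such that
\begin{equation}\label{var}
h^\alpha_t(y)=\max_x\left\{h^\alpha_s(x)+L([x]_s,[y]_t)\right\}\qquad(s<t)\,.
\end{equation}
Its differences up to time $t$ depend only on the rows $\le t$. The variables $h^\alpha_t(x)-h^\alpha_t(x-1)+2$, $x\in\Z$, are independent exponentials of mean $2+\alpha$. The maximizer in \eqref{var} is the exit point $Z_\alpha(y)$. It is almost surely unique and non-decreasing in $y$. With $\tau=t-s$, it satisfies \cite{BCS,S}
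\begin{equation}\label{exit}
\P\left(\left|Z_\alpha(y)-y-\tau\left(1-(1+\alpha)^{-2}\right)\right|>z\tau^{2/3}\right)\le Cz^{-3}\,.
\end{equation}
Rotation gives functions $\bar h^\alpha$ with $\bar h^\alpha_s(x)=\max_y\{L([x]_s,[y]_t)+\bar h^\alpha_t(y)\}$. The walk $\bar h^\alpha_s$ depends only on the rows $>s$, and we index it so that its drift is $\alpha$.

For $\alpha>0$, the pair $(h^{-\alpha}_t,h^\alpha_t)$ has a queueing description \cite{FS}. Take independent exponentials $U_x$ of mean $2-\alpha$ and $I_x$ of mean $2+\alpha$. Let $J_x=U_x+(J_{x-1}-I_x)^+$ be the stationary solution. The increments of the two walks, plus $2$, are jointly distributed as
\begin{equation}\label{queue}
U_x\qquad\mbox{and}\qquad U_x+(I_x-J_{x-1})^+\,.
\end{equation}
The variable $J_x$ is exponential with rate $2\alpha/(4-\alpha^2)$. By Burke's theorem, $J_x$, the increments of $h^\alpha_t$ up to $x$, and the family $(U_y,I_y)_{y>x}$ are independent.

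The first lemma is the lattice form of the comparison in \cite{CP}.

\begin{lem}\label{lem:comparison}
Let $x\le x'$, and suppose that $L([y]_s,[x]_t)$ is finite. If $Z_\alpha(x)\ge y$, then
$$L([y]_s,[x']_t)-L([y]_s,[x]_t)\le h^\alpha_t(x')-h^\alpha_t(x)\,.$$
If $Z_\alpha(x')\le y$, the opposite inequality holds.
\end{lem}

\begin{pf}
With $z=Z_\alpha(x)$, the right side is at least $L([z]_s,[x']_t)-L([z]_s,[x]_t)$. With $z=Z_\alpha(x')$, it is at most this difference. Apply \eqref{cross} in both cases.
\end{pf}

The next lemma says that, near an interior point of any geodesic, the increments of a profile do not depend on its starting point.

\begin{lem}\label{lem:plateau}
Let $\tau,d,M\ge1$ and $w=\lceil\tau^{2/3}\rceil$. Let $F$ be the event that there are $x,y,z,y_1,y_2\in[-Mw,Mw]$ such that $[x]_0$ lies on the geodesic from $[y]_{-\tau}$ to $[z]_\tau$, and
$$L([y_1]_{-\tau},[\,\cdot\,]_0)-L([y_2]_{-\tau},[\,\cdot\,]_0)$$
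is not a finite constant on $[x-d,x+d]$. Then $\P(F)\le CM^4(d/w)^{1/8}$.
\end{lem}

\begin{pf}
Put $A=w/d$. We may assume that $A$ is large and that $A\ge M^{32}$. Let $\alpha=C_0MA^{1/16}w^{-1/2}$, with $C_0$ a large constant. Then $\alpha\sqrt d$ is small. By \eqref{exit}, outside an event of probability $CA^{-3/16}$, the exit points at time $-\tau$ satisfy $Z_\alpha(-2Mw)\ge Mw$ and $Z_{-\alpha}(2Mw)\le-Mw$, and the rotated inequalities hold too.

Lemma \ref{lem:comparison} now applies on $[-2Mw,2Mw]$, for all $|y|,|z|\le Mw$. The increments of $L([y]_{-\tau},[\,\cdot\,]_0)$ lie between those of $h_0^{-\alpha}$ and $h_0^\alpha$. The increments of $L([\,\cdot\,]_0,[z]_\tau)$ lie between those of $\bar h_0^{-\alpha}$ and $\bar h_0^\alpha$.

Choose at most $CMA$ intervals $[e,e']$ of length $3d$, such that every possible $[x-d,x+d]$ lies in one of them. Put $\Theta=A^{1/16}\sqrt d$. Outside an event of probability $CMA\exp(-cA^{1/16})$, none of the four walks oscillates by more than $\Theta$ on any of these intervals. A point $x$ as in $F$ maximizes the sum of the two profiles. Hence, for one of the intervals:
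\begin{itemize}
\item[(i)] $h_0^{-\alpha}+\bar h_0^{-\alpha}$ exceeds its value at $e'$ by at most $2\Theta$ on $[e',e'+w/2]$;
\item[(ii)] $h_0^{\alpha}+\bar h_0^{\alpha}$ exceeds its value at $e$ by at most $2\Theta$ on $[e-w/2,e]$;
\item[(iii)] $h_0^\alpha-h_0^{-\alpha}$ is not constant on $[e,e']$.
\end{itemize}
These events are independent, by Burke's theorem applied on each side of time $0$.

The walks in (i) and (ii), read away from the interval, have steps distributed as $U_x-I_x$. The supremum of such a walk is the waiting time in the queue, so it is at most $2\Theta$ with probability at most $C\alpha\Theta$. It is attained after step $w/2$ with probability at most $Ce^{-c\alpha^2w}$. Thus (i) and (ii) each have probability at most $CMA^{-3/8}$.

By \eqref{queue}, event (iii) requires
$$J_e<\max_{e<j\le e'}\Big\{\sum_{e<i\le j}I_i-\sum_{e<i<j}U_i\Big\}\,.$$
The right side is independent of $J_e$ and has mean at most $C\sqrt d$. So (iii) has probability at most $C\alpha\sqrt d\le CMA^{-7/16}$. Summing the product over the intervals gives $CM^4A^{-3/16}$.
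\end{pf}

From now on $h=h^0$ and $\bar h=\bar h^0$. Following the maximizers for $h$ gives a backward geodesic from each point, and following those for $\bar h$ gives a forward geodesic. The next lemma is a form of the duality between coalescence and exit points \cite{P,S2}.

\begin{lem}\label{lem:dual}
Fix $t$, and let $\pi^x$ be the forward geodesic from $[x]_t$. The rows $>t$ determine a copy $L^*$ of $L$ on times $\ge t$, independent of the increments of $\bar h_t$, with the following property. Let $Z^*_v(y)$ be the maximizer of $z\mapsto-\bar h_t(z)+L^*([z]_t,[y]_v)$.
\begin{itemize}
\item[(a)] If $Z_v^*$ takes no value in $[x,x']$, then $\pi^x_v=\pi^{x'}_v$.
\item[(b)] If $Z^*_v(y)<x$, then $\pi^x_v\ge y$. If $Z^*_v(y)>x$, then $\pi^x_v\le y$.
\end{itemize}
\end{lem}

\begin{pf}
Put $b(x+v,v+1)=\bar h_v(x)-4v-2x$, so that $b(u)=\omega(u)+\max\{b(u+e_1),b(u+e_2)\}$. Consider the dual weights
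$$\omega^*(u)=\min\{b(u-e_1),b(u-e_2)\}-b(u)$$
in the rows $\ge t+2$. They are independent exponentials of mean one, independent of the increments of $b$ in row $t+1$ \cite{BCS,S2}. Shifted down by one row, they define $L^*$, and $-b$ satisfies their last-passage recursion.

Call the column $j$ open in row $v$ if $b(j,v+1)>b(j+1,v)$. The forward geodesic from $(i,v)$ leaves the row at the first open column $\ge i$. The dual geodesic from $(j,v+1)$ steps down at the last column $i'\le j$ for which $i'-1$ is open. So the former leaves at a column $\ge j$ if and only if $i'\le i$. Iterating over rows shows that $\pi^x_v\ge y$ if and only if $Z^*_v(y)\le x$. This implies (a) and (b).
\end{pf}

We also need two known tail bounds. The first, from \cite[Theorem 2]{LR}, states that for $i\ge j\ge1$,
\begin{equation}\label{LR}
\P\left(T((0,0),(i,j))\ge(\sqrt i+\sqrt j)^2+z\,i^{1/2}j^{-1/6}\right)\le Ce^{-cz}\,.
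\end{equation}
The second is the \emph{parallelogram bound} of \cite{BSS} and \cite[Theorem 4.2]{BGZ}. Fix $A\ge1$. Take a parallelogram whose length, width and slope are within a factor $A$ of $n$, $n^{2/3}$ and $1$. With probability at least $1-C_Ae^{-c_Az}$, any two of its cells $u\le v$, with $v-u=(i,j)$ and $i+j\ge n/A$, are joined inside it by a path whose sum of weights is at least $(\sqrt i+\sqrt j)^2-zn^{1/3}$.

A \emph{strip of scale $n$} consists of the rows between two times $s$ and $t$ with $n\le t-s\le3n$. For such a strip put $w=\lceil n^{2/3}\rceil$ and $\br y=1+|y|/w$. Let $K(x)$ be the least $K\ge1$ such that, for all $y$ and $z$,
\begin{align}
L([y]_{s'},[z]_{t'})&\le\sqrt w\left(K\br{y-x}^{1/4}-|z-y|/2w\right)&&(s\le s'\le t'\le t),\label{R1}\\
L([y]_s,[z]_t)&\ge-\sqrt w\,K\br{y-x}^{1/4}\br{z-y}^2&&(|z-y|\le n/2).\label{R2}
\end{align}
Let $H(x)$ be the least $H\ge1$ such that $|h_s(y)-h_s(x)|\le\sqrt w\,H\br{y-x}^{3/4}$ for all $y$. Define $\bar H(x)$ in the same way from $\bar h_t$.

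\begin{lem}\label{lem:regular}
The variable $K(x)$ has bounded moments.
\end{lem}

\begin{pf}
After centring, the limit shape for duration $\tau$ and displacement $d$ is $-(\sqrt{\tau+d}-\sqrt\tau)^2$. For \eqref{R2}, apply the parallelogram bound to each pair of intervals of length $w$ and take a union bound.

For \eqref{R1}, round $y$ down and $z$ up to multiples $\hat y,\hat z$ of $w$. Put $p=[\hat y]_{s-n}$ and $q=[\hat z]_{t+n}$. Then
$$L([y]_{s'},[z]_{t'})\le L(p,q)-L(p,[y]_{s'})-L([z]_{t'},q)\,.$$
The parallelogram bound controls the last two terms, uniformly in the points that round to $\hat y$ and $\hat z$. The limit shape for $L(p,q)$ is at most $\sqrt w\,(C-3|z-y|/4w)$. By \eqref{LR}, the probability that \eqref{R1} fails for given $\hat y,\hat z$ is therefore at most $C\exp(-c(K\br{\hat y-x}^{1/4}+|\hat z-\hat y|/w)^{1/2})$. Sum over $\hat y$ and $\hat z$.
\end{pf}

We now define the equilibrium geodesic. It plays the role of a long geodesic seen from a typical point, as in \cite{MSZ}. Let $S_v=h_v+\bar h_v$, which is a symmetric random walk. Let $\gamma^s$ consist of the backward and forward geodesics from the maximizer of $S_s$ on $[-R,R]$.

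\begin{lem}\label{lem:palm}
Take a strip of scale $n$ from time $s$ to time $t$. Let $b=w\lfloor\gamma^s_s/w\rfloor$. Let $Y\ge0$ be a function of the weights in the strip, and let $Y(x)$ be its translate by $x$. Then, uniformly in $R$,
$$\E\left[Y(b)\,(H(b)+\bar H(b))^p\right]\le C_p\|Y\|_2\,.$$
\end{lem}

\begin{pf}
The walk $h_s+\bar h_t$ is independent of the strip. Fix a multiple $x$ of $w$, and let $\sqrt w\,X_j$ be the increment of this walk from $x$ to $x+jw$. We first show that, for $A\ge1$,
\begin{equation}\label{persist}
\P\left(X_j\le A(1+j)^{1/4}\mbox{ for }0\le j\le l\right)\le CA^2(1+l)^{-1/2}\,.
\end{equation}
Let $\sigma$ be the first violation. For $j\ge1$, Harris' inequality and optional stopping give
$$c\sqrt j\,\P(\sigma>j)\le\E[X_j^-;\sigma>j]\le\E X^+_{\sigma\wedge j}\le CA\,\E(\sigma\wedge j)^{1/4}\,.$$
The overshoot is covered by $\sum_i\E(X_i-X_{i-1}-i^{1/4})^+\le C$. Put $\Theta=1\vee\max_{j\le l}\sqrt j\,\P(\sigma>j)$. Then $\E(\sigma\wedge l)^{1/4}\le C\sqrt\Theta$, so $\Theta\le CA\sqrt\Theta$. This proves \eqref{persist}.

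Condition on the strip and write $K=K(x)$. Suppose that $b=x$ and $H(x)+\bar H(x)\in[z,2z)$, with $z$ dyadic. By \eqref{R1}, the maximum of $S_s$ exceeds $h_s(x)+\bar h_t(x)$ by at most $C\sqrt w(K+z^4)$. By \eqref{R2}, it follows that
$$X_j\le C(K+z^4)(1+|j|)^{1/4}\qquad\mbox{whenever }|x+jw|\le R\,.$$
If $z\ge4$, there is also an $i\ge0$ such that $h_s$ or $\bar h_t$ oscillates by at least $cz2^{3i/4}\sqrt w$ within distance $2^iw$ of $x$. This has probability at most $C\exp(-cz2^{i/4})$. For $z=2$, take $i=0$ and bound this probability by one.

Beyond distance $2^iw$ the increments are independent of that event. Apply \eqref{persist} there on both sides, with $A=C(K+z^4)2^i$. Summing over $i$ and $z$, we get
$$\E\left[(H(x)+\bar H(x))^p;\,b=x\mid\mbox{strip}\right]\le C_pK^4\left((1+l_-)(1+l_+)\right)^{-1/2}\,,$$
where $l_\pm$ count the multiples of $w$ in $[-R,R]$ on the two sides of $x$. The last factor has a bounded sum over $x$. Finally, $\E[YK^4]\le C\|Y\|_2$.
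\end{pf}

For fixed $s$ and $s'$, we have $\P(\gamma^s=\gamma^{s'})\to1$ as $R\to\infty$. Indeed, by the arcsine law, both maximizers lie in $[-R+\sqrt R,R-\sqrt R]$ with high probability. By monotonicity, the geodesics from them then stay in $[-R,R]$ between the two times, again with high probability. The value of $S$ does not decrease when we follow a forward or a backward geodesic. So the two maxima are equal, and uniqueness gives $\gamma^s=\gamma^{s'}$.

We therefore write simply $\gamma$. Only countably many variables, indexed relative to $\gamma$, will occur. We let $R\to\infty$ along a sequence on which they converge jointly in law, and denote the limit by $\P^*$. It is invariant under time shifts, and $\gamma_v$ maximizes $S_v$ for every $v$. Lemma \ref{lem:palm} and its rotated version hold under $\P^*$, by Fatou's lemma.

The \emph{deficit} of a path $\pi$ from time $s$ to time $t$ is $h_t(\pi_t)-h_s(\pi_s)$ minus its weight. Deficits are non-negative and additive, and $\gamma$ has deficit zero. For a strip of scale $n$, put
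$$Q=C(K(b)+H(b))^4\,.$$
This variable has bounded moments under $\P^*$, and it depends only on $\gamma_s$ and the rows $\le t$. If $\pi$ crosses the strip with deficit at most $\delta$, and is at some time within distance $d$ of $\gamma$, then
\begin{equation}\label{reach}
\max_{s\le v\le t}|\pi_v-\gamma_s|+1\le Qw+C(d+\delta\sqrt w)\,.
\end{equation}
To see this, let the range of $\pi$ have diameter $zw$ and distance $z_0w$ from $b$. Split $\pi$ at the point farthest from its start, and compare it with the geodesic from $[\pi_t]_s$ to $[\pi_t]_t$. By \eqref{R1} and \eqref{R2},
$$z/4\le C(K+H)(1+z+z_0)^{3/4}+\delta/\sqrt w\,.$$
Hence $z\le C((K+H)^4+z_0+\delta/\sqrt w)$. Apply this first to $\gamma$ and then to $\pi$.

\section{Proof of Theorem \ref{thm:upper}}

We treat two kinds of defect together. Let $L^a$ be the passage time after each weight $\omega$ on diagonal $a$ is replaced by $\omega-\kappa(\omega)$. With $N_0$ a large absolute constant, the two cases are:
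\begin{itemize}
\item[(I)] $0\le\kappa(\omega)\le\eps\omega$, where we put $n_0=N_0$ and $\beta=\eps N_0^{2/3}$;
\item[(II)] $\kappa$ is a constant $\vartheta\ge1$, where we put $n_0=N_0\lceil\vartheta^3\rceil$ and $\beta=1$.
\end{itemize}
The constants in Lemmas \ref{lem:two}--\ref{lem:gain} do not depend on $\kappa$ or on $N_0$, provided that $N_0$ is large.

Define the \emph{loss} $\ell_a=L-L^a\ge0$. If $p'$ lies on the unperturbed geodesic from $p$ to $q$, then
\begin{equation}\label{sub}
\ell_a(p,q)\le\ell_a(p,p')+\ell_a(p',q)\,.
\end{equation}
Let $G_a(s,t)$ be the largest loss between two points with times in $[s,t]$, and let $G(n)=G_0(0,n)$. By \eqref{sub}, $G_a$ is subadditive over adjacent time intervals. Cutting a geodesic down to the part between its first and last cells on the defect does not decrease its loss. So the maximum is attained between two such cells, and $G(n)=D_n$ when $\kappa(\omega)=\eps\omega$.

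Put $n_k=5^kn_0$ and $\rho=5^{-1/12}$. We measure the worst loss by
$$g_0=\beta\,,\qquad g_k=n_k^{-1/3}\,\E G(n_k)\quad(k\ge1)\,,\qquad u_k=\max_{0\le i\le k}\rho^{k-i}g_i\,.$$
We measure the typical loss by
$$\Lambda(n)=\E^*\sum_a\ell_a([\gamma_0]_0,[\gamma_n]_n)\,,\qquad\la_k=\Lambda(n_k)/n_k\,.$$
By \eqref{sub}, $\Lambda$ is subadditive, so $\la_k$ is non-increasing.

\begin{lem}\label{lem:two}
After division by $n^{1/3}$, both
$$\max_{1\le i\le j\le n}\left(4(j-i)-T^{(2)}((i,i),(j,j))\right)^+\qquad\mbox{and}\qquad\max_{u\le v\mbox{\scriptsize\ in }[1,n]^2}\left(T-T^{(2)}\right)(u,v)$$
have bounded moments.
\end{lem}

\begin{pf}
Let $V(s,t)$ be the largest weight of a path from $[2]_s$ to $[2]_t$ that avoids diagonal $0$. It is superadditive. The parallelogram bound gives $\|V(s,t)^-\|_p\le C_p(t-s)^{1/3}$. Every interval is a union of dyadic intervals, at most two of each length. Hence, for $p>3$,
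$$\Big\|\max_{0\le s\le t\le n}V(s,t)^-\Big\|_p\le C_p\sum_{2^l\le n}(n2^{-l})^{1/p}\,2^{l/3}\le C_pn^{1/3}\,.$$
For $j\ge i+2$ we have $T^{(2)}((i,i),(j,j))\ge4(j-i-2)+V(i,j-2)$. This gives the first claim. For the second, reroute the geodesic between its first and last diagonal cells, and use \eqref{R1} to bound the part that is replaced.
\end{pf}

\begin{lem}\label{lem:moments}
For all $k$ and $p$, we have $\|G(n_k)\|_p\le C_pu_kn_k^{1/3}$. Moreover,
\begin{equation}\label{lau}
\la_k\le Cn_k^{-1/3}\|G(n_k)\|_4\le Cu_k\,.
\end{equation}
\end{lem}

\begin{pf}
For $k=0$, the first bound is immediate in case (I) and follows from Lemma \ref{lem:two} in case (II). Next, $G(n_{k+1})$ is at most a sum of five independent copies of $X=G(n_k)$. Let $p\ge5$ be an integer. Expanding the power, and using the log-convexity of moments and Young's inequality, we get
$$\E G(n_{k+1})^p\le5\,\E X^p+C_p\,\E X\,\E X^{p-1}\le6\,\E X^p+C_p(\E X)^p\,.$$
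The sequence $u_kn_k^{1/3}$ grows at each step by a factor of at least $5^{1/4}>6^{1/p}$. The first bound follows by induction.

Only the diagonals visited by $\gamma$ contribute to $\Lambda(n)$. By \eqref{reach}, their total contribution is at most $CQ^2\sum_aG_a(0,n)\br{a-b}^{-2}$. Lemmas \ref{lem:regular} and \ref{lem:palm} bound its mean by $Cw\|G(n)\|_4$.
\end{pf}

We now use local comparison to replace the worst pair of endpoints by two intervals of endpoints.

\begin{lem}\label{lem:windows}
There are constants $m,M,\eta,p_0,c_0>0$ with the following property. Suppose that $k\ge m$ and $u_k=g_k$. Put $n=n_{k-m}$, $w=\lceil n^{2/3}\rceil$ and $\delta_0=c_0u_k\sqrt w$. Let $E(a)$ be the event that there are intervals $I,I'\subset[a-Mw,a+Mw]$, of length at least $\eta w$, such that every geodesic $\pi$ from $I$ at time $-n$ to $I'$ at time $2n$ satisfies
$$\ell_a([\pi_0]_0,[\pi_n]_n)\ge2\delta_0\,.$$
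Then $\P(E(a))\ge p_0$.
\end{lem}

\begin{pf}
Take $a=0$ and write $\Gamma=\E G(n_k)=u_kn_k^{1/3}$. Split $[0,n_k]$ into $5^m$ blocks of length $n$. Let $G^{\max}$ be the largest value of $G_0$ on a block. Lemma \ref{lem:moments} with $p=8$ gives $\E G^{\max}\le C5^{m/8-m/4}\Gamma$. Fix $m$ so that $6\,\E G^{\max}\le\Gamma/2$. Since $\|G(n_k)\|_2\le C\Gamma$, the Cauchy--Schwarz inequality gives
$$\P\left(G(n_k)\ge6G^{\max}+\Gamma/4\right)\ge c_1>0\,.$$

On this event, take a geodesic $\pi$ between diagonal cells whose loss is $G(n_k)$. Discard the first three and the last three blocks that it meets. By \eqref{sub}, its loss on one of the remaining blocks is at least $5^{-m}\Gamma/4$. This is at least $2\delta_0$ if $c_0$ is small. Label that block $[0,n]$. Then $\pi$ is defined on $[-2n,3n]$.

We impose three conditions, each of which fails with probability at most $c_1/6$.
\begin{itemize}
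\item All geodesics between diagonal cells in $[1,n_k]^2$ stay within $(M-1)w$ of the diagonal. This holds for large $M$, by \eqref{R1} and Lemma \ref{lem:two}.
\item All geodesics across three consecutive blocks, with endpoints in $[-Mw,Mw]$, stay in $[-M'w,M'w]$. This holds for large $M'$, by Lemma \ref{lem:regular}.
\item Neither the event $F$ of Lemma \ref{lem:plateau}, with parameters $\tau=n$, $d=\lceil\eta w\rceil$ and $M'$, nor its rotation occurs at an endpoint of a block. This holds for small $\eta$.
\end{itemize}

Let $I$ and $I'$ be the intervals of radius $d$ around $\pi_{-n}$ and $\pi_{2n}$. For $x\in I$ and $y\in I'$, the positions of the geodesic at times $0$ and $n$ maximize
$$L([x]_{-n},[z]_0)+L([z]_0,[z']_n)+L([z']_n,[y]_{2n})$$
over $|z|,|z'|\le M'w$. By the third condition, changing $x$ or $y$ only adds a constant to this function. So the maximizer is always $(\pi_0,\pi_n)$. A union bound over the choice of block gives the lemma, with $p_0=5^{-m}c_1/2$.
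\end{pf}

\begin{lem}\label{lem:gain}
If $k\ge m$ and $u_k=g_k$, then
$$\la_{k-m}\ge cu_k\qquad\mbox{and}\qquad\la_{k-m}-\la_{k-m+1}\ge cu_k\min\{u_k,1\}\,.$$
\end{lem}

\begin{pf}
Keep the notation of Lemma \ref{lem:windows}, and let $0<\delta\le\sqrt w$. Call $a$ \emph{avoidable} if $|\gamma_{-n}-a|\le Mw$ and
$$\ell_a([\gamma_0]_0,[\gamma_n]_n)\ge2\delta_0\,,\qquad\ell_a([\gamma_{-2n}]_{-2n},[\gamma_{3n}]_{3n})\le\delta\,.$$
We will prove that
\begin{equation}\label{avoid}
\E^*\#\{a\mbox{ avoidable}\}\ge c\,\delta\sqrt w\,.
\end{equation}
Taking $\delta=\sqrt w$ gives the first claim. Taking $\delta=\min\{\delta_0,\sqrt w\}$, and using \eqref{sub} for the other diagonals, gives $5\Lambda(n)-\Lambda(5n)\ge c\delta_0\delta\sqrt w$. This is the second claim.

\smallskip
\emph{Step 1: the event $E(a)$ occurs near $\gamma$.} Consider $l$ translates of $E(a)$ in time, by consecutive multiples of $3n$. They are independent. Apply Lemma \ref{lem:palm} to the union of their strips, at its own scale $3nl$, with corresponding width $W$. Take for $Y(x)$ the fraction of $a\in[x,x+W)$ for which none of the translates occurs. Since $\|Y\|_2\le(1-p_0)^{l/2}$, we can fix $l$ so that $\E^*Y(b)\le1/2$. One of the translates then occurs for at least $W/2l$ values of $a\in[b,b+W)$, on average.

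Shift time so that this translate is $E(a)$ itself. Let $K,H,\bar H$ refer to the strip from $-n$ to $2n$, and define
$$A(a)=E(a)\cap\left\{|\gamma_{-n}-a|\le M_1w\mbox{ and }K(a),H(a),\bar H(a)\le M_1\right\}.$$
By Lemma \ref{lem:palm} and \eqref{reach}, a large constant $M_1$ gives $\sum_a\P(A(a))\ge cw$ for all large $R$ in our sequence. Here $\gamma=\gamma^{-n}$, and we may restrict the sum to $|a|\le R-\sqrt R$. It remains to show that $a$ is avoidable with probability at least $c\delta w^{-1/2}\P(A(a))$.

\smallskip
\emph{Step 2: two routes of almost equal weight.} Translate so that $a=0$. Until the end of the proof, heights are measured in units of $\sqrt w$. Write $h=h_{-n}$ and $\bar h=\bar h_{2n}$. The pair $(\gamma_{-n},\gamma_{2n})$ maximizes
$$\Phi(x,y)=h(x)+L([x]_{-n},[y]_{2n})+\bar h(y)\,,$$
where $x$ ranges over the translate of $[-R,R]$.

Let $B$ be a large even integer; constants in $O(\cdot)$ will not depend on $B$. Condition on the strip and on the differences of $h$ and $\bar h$ between points outside $(-2Bw,2Bw)$. Suppose that $A(0)$ has positive conditional probability. Then $E(0)$ holds and $K(0)\le M_1$. We can also choose the additive constants so that, outside this interval, $|h(x)|$ and $|\bar h(x)|$ are at most $M_1\br x^{3/4}$, and $\Phi\le O(1)$ for pairs with both coordinates outside. Inside the interval, $h$ and $\bar h$ are independent random walk bridges.

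Put $J=[Bw,(B+1)w]$. We prescribe a piecewise linear shape for $h$. It has tents of height $B$ over $I$ and $J$, and a tent of depth $B^3$ over $-J$. It vanishes elsewhere, apart from ramps of length $w$ to the two boundary values. The shape for $\bar h$ is the same, with $I'$ in place of $I$. After scaling, these shapes have bounded Lipschitz constants. The invariance principle for bridges and the support theorem therefore show that, with probability at least $c(B)$, both bridges stay within distance $1$ of their shapes.

Let $V_1$ and $V_2$ be the maxima of $\Phi$ over $I\times I'$ and $J\times J$. By \eqref{R1} and \eqref{R2}, both equal $2B+O(B^{3/4})$. To tune their difference, let $\Sigma_1,\Sigma_2$ be the sums of the exponential variables that make up $\bar h$ on the two intervals of length $w$ adjacent to $J$. Condition on $h$, on $\Sigma_1+\Sigma_2$, on the ratios of the variables within each interval, and on all other increments of $\bar h$. Then $\Sigma_1/(\Sigma_1+\Sigma_2)$ has the Beta$(w,w)$ law.

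Changing $\Sigma_1$ shifts $\bar h$ rigidly on $J$. It moves $\bar h$ by no more on the two adjacent intervals, and changes nothing elsewhere. In our units, the density of this shift is at least $c(B)$ on the range $O(B^{3/4})$ that we need. Hence, with conditional probability at least $c(B)\delta/\sqrt w$, the bridges are within $O(B^{3/4})$ of their shapes and
$$0<V_1-V_2<\delta/\sqrt w\,.$$

For a pair with at least one coordinate in $(-2Bw,2Bw)$, \eqref{R1} now gives
$$\Phi(x,y)\le B\left(1_{I\cup J}(x)+1_{I'\cup J}(y)\right)-|y-x|/4w+O(B^{3/4})\,.$$
For large $B$, the global maximum is therefore $V_1$. Thus $\gamma$ goes from $I$ to $I'$, and its loss on $[0,n]$ is as required. Let $\gamma'$ be the geodesic that realizes $V_2$, extended by the backward and forward geodesics from its ends. By \eqref{R1} and \eqref{R2}, it stays to the right of $Bw/2$ between times $-n$ and $2n$.

\smallskip
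\emph{Step 3: the routes merge away from the defect.} Apply Lemma \ref{lem:dual} at time $2n$. Independently of everything used so far, $L^*$ satisfies \eqref{R1} and \eqref{R2} on $[2n,3n]$, with an absolute constant for $K$, with probability at least $1/2$. Assume that it does. For $N_0$ large, all the displacements to which we apply \eqref{R2} are less than $n/2$.

Compare the values of $-\bar h(z)+L^*([z]_{2n},[3Bw]_{3n})$. For $z\in[-Mw,(B+1)w]$, the value is at most $-B+O(B^{3/4})$. For $z=3Bw$, it is at least $-O(B^{3/4})$. At the centre of $-J$, it is at least $B^3-O(B^{9/4})$. So the whole interval is beaten by a point on its right and by a point on its left. By \eqref{cross}, the first point still beats it for all targets to the right of $3Bw$, and the second for all targets to the left. Lemma \ref{lem:dual}(a) gives $\gamma_{3n}=\gamma'_{3n}$.

Next, let $\sigma$ be the $L^*$-geodesic from $[Bw/2]_{2n}$ to $[Bw/2]_{3n}$. It stays to the right of $Bw/4$. For its endpoint as target, the starting point $Bw/2$ has value at least $-O(B^{3/4})$, while every $z\ge Bw$ has value at most $-B/8$. If $Z^*_v(\sigma_v)\ge Bw$ for some $v$, following $\sigma$ after time $v$ would contradict this. By Lemma \ref{lem:dual}(b), $\gamma'_v\ge\sigma_v$ throughout $[2n,3n]$.

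Statements (a) and (b), and the bounds used here, are symmetric between left and right. So the same argument applies, independently, on $[-2n,-n]$. With conditional probability at least $1/4$, the path $\gamma'$ thus joins $[\gamma_{-2n}]_{-2n}$ to $[\gamma_{3n}]_{3n}$ without visiting diagonal $0$. In the original units, its weight is less than that of $\gamma$ by at most $\delta$. This makes $0$ avoidable and proves \eqref{avoid}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:upper}]
From now on $N_0$ is fixed, so $\beta\le C$. By \eqref{lau}, $\la_k\le\la_0\le C\beta$. Put $\la_j=\la_0+\beta$ for $j<0$.

Given $k$, let $i$ attain the maximum in the definition of $u_k$. Then $u_i=g_i$ and $u_k=\rho^{k-i}u_i$. If $i\ge m$, Lemma \ref{lem:gain} applies to $i$, and its first inequality shows that $u_i\le C$. If $i<m$, then $u_i\le C\beta=C(\la_{-1}-\la_0)$. In both cases,
\begin{equation}\label{ula}
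u_k\le C\max_{j\le k}\rho^{k-j}\la_j\qquad\mbox{and}\qquad u_k^2\le C\sum_{j\le k}\rho^{2(k-j)}(\la_j-\la_{j+1})\,.
\end{equation}

Put $\mu_k=\sum_{j\le k}\rho^{2(k-j)}\la_j$. The last sum in \eqref{ula} is $\mu_k-\mu_{k+1}$. By \eqref{lau}, $\la_j\le C\rho^{j-k}u_k$ for all $j\le k$, so $\mu_k\le Cu_k$. Therefore
$$\mu_{k+1}\le\mu_k-c\mu_k^2\,.$$
It follows that $1/\mu_k\ge c(\beta^{-1}+k)$. Since $\la_k\le\mu_k$, the first part of \eqref{ula} gives
\begin{equation}\label{decay}
g_k\le u_k\le\frac C{\beta^{-1}+k}\,.
\end{equation}
Take $\kappa(\omega)=\eps\omega$. As $D_n$ is non-decreasing in $n$, this proves the theorem.
\end{pf}

\section{Proof of Theorem \ref{thm:lower}}

In this section $\kappa(\omega)=\eps\min\{\omega,1\}$, so $G(n)\le D_n$. We must show that the improvement on one scale is at most quadratic. For $\delta\ge0$, define the near tie
$$\cT(v,d)=\left\{S_v(y)\ge S_v(\gamma_v)-\delta\mbox{ for some }y\mbox{ with }|y-\gamma_v|\ge d\right\}.$$

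\begin{lem}\label{lem:tie}
For each time $v$ and integer $d\ge1$, there is a variable $\xi$, with bounded moments under $\P^*$, such that
$$\E^*[Y;\cT(v,d)]\le d^{-1/2}\,\E^*[Y\delta\,\xi]\,.$$
Here $Y$ and $\delta$ are any non-negative functions of $\gamma_v$ and the rows $\le v$ that do not involve the weight of the cell $(\gamma_v+v,v)$.
\end{lem}

The earlier positions of $\gamma$ are functions of this kind.

\medskip
\begin{pf}
By truncation, it is enough to work at finite $R$ with $\gamma=\gamma^v$. Fix $x$, and first consider $y\ge x+d$. Let $\Sigma$ be the sum of the $d$ exponential variables that make up $\bar h_v$ on $[x,x+d]$. Its gamma density satisfies $\varphi'(z)=((d-1)/z-1/2)\varphi(z)$ and $\varphi(d)\le C\P(\Sigma<d)$. Put $\chi=(1+|\Sigma-2d|)/d$. Integrating $\varphi'$, we find
\begin{equation}\label{gamma}
\varphi(z)\le C\E[\chi;\Sigma>z]\quad(z\ge0)\,,\qquad\varphi(z)\le C\E[\chi;\Sigma<z]\quad(z\ge d)\,.
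\end{equation}

Condition on the rows $\le v$, on the ratios of these $d$ variables, and on the other increments of $\bar h_v$. Increasing $\Sigma$ lowers $S_v(y)-S_v(x)$ for $y>x$, and does so at unit rate for $y\ge x+d$. So $\{\gamma_v=x\}$ has the form $\{\Sigma>z_0\}$, and the near tie requires $\Sigma\le z_0+\delta$. By \eqref{gamma}, the conditional probability of both events is at most $C\delta\,\E[\chi;\gamma_v=x]$.

For $y\le x-d$, define $\Sigma$ on $[x-d,x]$. Now $\{\gamma_v=x\}$ has the form $\{\Sigma<z_0\}$. The second part of \eqref{gamma} gives the same bound on the event $\{\Sigma>d\}$.

On $\{\Sigma\le d\}$ we have $\chi\ge1$. Here we condition on all weights except that of the cell $(x+v,v)$. Raising this weight raises $S_v(x)$ at unit rate. It does not change $S_v$ to the left of $x$, and raises it at most at unit rate to the right. By the memoryless property, the near tie has conditional probability at most $\delta$, given $\gamma_v=x$.

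Sum over $x$, and let $\xi$ be $C\sqrt d$ times the sum of the two variables $\chi$. Its moments are bounded by the rotated form of Lemma \ref{lem:palm}, at scale $\lceil d^{3/2}\rceil$.
\end{pf}

\begin{lem}\label{lem:quadratic}
For $1\le s,t\le n_k$, we have $\Lambda(s)+\Lambda(t)-\Lambda(s+t)\le Cu_k^2n_k$.
\end{lem}

\begin{pf}
Write $n=n_k$, $u=u_k\le C$ and $W=\lceil n^{2/3}\rceil$. Let $p=[\gamma_{-s}]_{-s}$ and $q=[\gamma_t]_t$. We have to bound $\E^*\sum_aJ_a$, where
$$J_a=\ell_a(p,[\gamma_0]_0)+\ell_a([\gamma_0]_0,q)-\ell_a(p,q)\,.$$

\emph{Step 1: reduction to one piece of the defect.} Fix $a$. Let $[x]_0$ lie on an $L^a$-optimal path from $p$ to $q$, and put $\Delta=L(p,q)-L(p,[x]_0)-L([x]_0,q)\ge0$. Then
\begin{equation}\label{split}
J_a+\Delta=\big(\ell_a(p,[\gamma_0]_0)-\ell_a(p,[x]_0)\big)+\big(\ell_a([\gamma_0]_0,q)-\ell_a([x]_0,q)\big)\,.
\end{equation}
For dyadic $\tau$, let $f_\tau$ be the passage time from $p$ when the defect is present only in the rows $\le1-\tau$. Put $\psi_\tau=f_{2\tau}-f_\tau$. At time $0$ we have $\ell_a(p,\cdot)=\sum_{\tau\le s}\psi_\tau$. Moreover, $0\le\psi_\tau\le\eps+G_a(1-2\tau,-\tau)$. Decompose the second bracket in the same way.

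Put $w=\lceil\tau^{2/3}\rceil$ and $\zeta=w/W$. The sum of $\zeta^{1/16}$ over dyadic $\tau\le n$ is bounded. So if $J_a>0$, one of the terms in the decomposition of \eqref{split} is at least $c\zeta^{1/16}(J_a+\Delta)$. By rotation, it suffices to treat the terms of the first bracket. For such a term,
\begin{equation}\label{Ba}
\psi_\tau([\gamma_0]_0)>\psi_\tau([x]_0)\qquad\mbox{and}\qquad J_a+\Delta\le X:=C\zeta^{-1/16}\left(\eps+G_a(1-2\tau,-\tau)\right).
\end{equation}
Fix $\tau$ and call this event $B_a$. The lemma will follow from
\begin{equation}\label{goal}
\E^*\sum_aX1_{B_a}\le Cu^2n\,\zeta^{1/32}\,.
\end{equation}
Put $\delta=X+\eps+G_a(-2n,-\tau)$. Both $X$ and $\delta$ depend on $a$, and only on the rows $\le-\tau$. Lemma \ref{lem:moments}, together with $G(\tau)\le\eps\tau$ for $\tau\le n_0$, shows that
\begin{equation}\label{sizes}
X/(u\sqrt W\zeta^{5/16})\quad\mbox{and}\quad\delta/(u\sqrt W)\quad\mbox{have bounded moments under }\P\,.
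\end{equation}

\emph{Step 2: two paths that remain distinct.} On $B_a$, let $\pi$ be optimal for $f_{2\tau}([\gamma_0]_0)$, and let $\pi'$ be optimal for $f_\tau([x]_0)$. Continue both to $q$ by geodesics, and back to time $-2n$ along $\gamma$. Their unperturbed weights are within $\delta$ of the weight of $\gamma$. Hence both have deficit at most $\delta$, and $S$ is within $\delta$ of its maximum along both.

Neither $f_\tau$ nor $f_{2\tau}$ sees a defect after time $1-\tau$. Therefore, for $1-\tau\le v\le0$,
\begin{equation}\label{distinct}
\psi_\tau([\pi_v]_v)\ge\psi_\tau([\gamma_0]_0)>\psi_\tau([x]_0)\ge\psi_\tau([\pi'_v]_v)\,.
\end{equation}
Since $\psi_\tau([\gamma_0]_0)>0$, the path $\pi$ visits diagonal $a$ between times $-2\tau$ and $1-\tau$. Let $Q'$ be the variable $Q$ of the strip $[-2n,1-\tau]$. By \eqref{reach}, the event
$$A_a=\{|a-\gamma_{-2n}|\le Q'W+C\delta\sqrt W\}$$
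occurs.

Suppose first that $\tau$ exceeds a large constant. Put $v_0=2-\tau$ and $d_0=\lceil\sqrt{wW}\rceil$. Either $\cT(v_0,d_0)$ occurs, or $\pi$ is within $d_0$ of $\gamma$ at time $v_0$. In the latter case, \eqref{reach} for the strip $[-2\tau,v_0]$ gives the event
$$A'_a=\{|a-\gamma_{-2\tau}|\le Qw+C(d_0+\delta\sqrt w)\}\,.$$

For $j\ge1$, put $d_j=\lceil2^{-j}w\rceil$ and $\sigma_j=\lfloor\tau/10j^2\rfloor$, stopping at the first $j$ with $d_j=1$. Choose consecutive time intervals $[v_j-\sigma_j,v_j+\sigma_j]$ inside $[v_0,0]$. By \eqref{distinct}, there is a first $j\ge1$ for which $\pi$ or $\pi'$ is at distance at least $d_j$ from $\gamma$ at time $v_j$. Then $\cT(v_j,d_j)$ occurs.

Assume that $\delta\le\sqrt w$, and let $1\le i<j$. Let $y,y'$ be the points of $\pi,\pi'$ at time $v_i-\sigma_i$, and let $z,z'$ be their points at time $v_i$. If $L(y,\cdot)-L(y',\cdot)$ were constant within distance $d_i$ of $\gamma_{v_i}$, we would have
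$$f_{2\tau}(z')-f_{2\tau}(z)\ge L(y,z')-L(y,z)=L(y',z')-L(y',z)\ge f_\tau(z')-f_\tau(z)\,.$$
This contradicts \eqref{distinct}.

Now let $Q$ and $b$ refer to the strip $[-2\tau,v_j-1]$. By \eqref{reach}, either $Q>2^{j/200}$, or the event $F$ of Lemma \ref{lem:plateau} occurs around $[b]_{v_i}$, with parameters $\sigma_i$, $d_i$ and $M=Cj^22^{j/200}$, for every $i\in[j/2,j)$. Call this alternative $E_j$.

For a fixed centre $b$, these events $F$ are independent. Each has probability at most $Cj^C2^{j/50-j/16}$. Lemma \ref{lem:palm} and the moments of $Q$ therefore give
\begin{equation}\label{Ej}
\P^*(E_j)\le C_l2^{-lj}\qquad\mbox{for every }l\,.
\end{equation}
We have shown that
$$1_{B_a}\le1_{A_a}\Big(1_{\cT(v_0,d_0)}+1_{A'_a}\Big(\frac\delta{\sqrt w}+\sum_{j\ge1}1_{E_j}1_{\cT(v_j,d_j)}\Big)\Big)\,.$$

\emph{Step 3: taking expectations.} The factors that multiply $1_{\cT(v_j,d_j)}$ depend only on earlier rows and on earlier positions of $\gamma$. So Lemma \ref{lem:tie} applies. Define a measure $\nu$ by $\int Y\,d\nu=W^{-1}\E^*\sum_aY_a1_{A_a}$. Then
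\begin{equation}\label{holder}
\E^*\sum_aX1_{B_a}\le CW\int X\delta\Big(\frac{\xi_0}{\sqrt{d_0}}+\frac{1_{A'}}{\sqrt w}\Big(1+\sum_{j\ge1}2^{j/2}\xi_j1_{E_j}\Big)\Big)d\nu\,.
\end{equation}

For bounded $\tau$, we use only the near tie $\cT(0,1)$, which holds because $x\ne\gamma_0$. We apply Lemma \ref{lem:tie} on the event that some path from $[\gamma_{-2n}]_{-2n}$ to $[\gamma_0]_0$, of deficit at most $\delta$, visits diagonal $a$ between times $-2\tau$ and $1-\tau$. This event does not involve the weight of the last cell, which all these paths share. It implies $A_a\cap A'_a$, with $v_0=0$. So \eqref{holder} still holds, with the single term $j=1$ and with $E_1$ the sure event.

With $b$ and $\br{\cdot}$ now referring to the strip $[-2n,1-\tau]$, we have $1_{A_a}\le C(Q'+\delta/\sqrt W)^2\br{a-b}^{-2}$. By Lemma \ref{lem:palm} and H\"older's inequality, $\nu$ therefore has bounded mass. For the same reason, \eqref{sizes}, \eqref{Ej} and the moment bounds for $Q$ and $\xi_j$ hold under $\nu$.

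Outside a set of $\nu$-measure $C\zeta$, both $Q$ and $\delta/\sqrt W$ are at most $\zeta^{-1/16}$. On the rest, $A'_a$ confines $a$ to an interval of length $CW\zeta^{7/16}$. Hence $\nu(A')\le C\zeta^{7/16}$. Apply H\"older's inequality in \eqref{holder}, with exponent $2$ for $1_{A'}$ and exponent $8$ for each of the other factors. The result is at most
$$Cu^2W^{3/2}\zeta^{5/16}\left(\zeta^{-1/4}+\zeta^{-1/2+7/32}\right)\le Cu^2n\,\zeta^{1/32}\,.$$
This is \eqref{goal}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:lower}]
Since $D_n$ increases with $\eps$, we may assume that $\eps$ is small. A path across a single row is determined by its endpoints, so $\Lambda(1)\ge\E^*\kappa(\omega(\gamma_0,1))$. Lemma \ref{lem:palm} with $n=1$ gives $\P^*(\omega(\gamma_0,1)\le z)\le C\sqrt z$. Hence $\Lambda(1)\ge c\eps$. By Lemma \ref{lem:quadratic} with $k=0$,
$$\la_0\ge c\eps-C\eps^2\ge c\beta\,.$$

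Four applications of Lemma \ref{lem:quadratic}, together with $u_{k+1}\le Cu_k$, give $\la_{k+1}\ge\la_k-Cu_k^2$. We claim that $\la_{j+1}\ge\rho\la_j$ for all $j\ge0$. If this holds for $j<k$, then \eqref{ula} gives $u_k\le C\la_k$. Since $\la_k\le C\eps$,
$$\la_{k+1}\ge\la_k-C\la_k^2\ge\rho\la_k\,.$$
This proves the claim, and it also shows that $1/\la_k\le C(\eps^{-1}+k)$.

Finally, \eqref{lau} and interpolation between $L^1$ and $L^8$ give
$$\la_k\le C\left(n_k^{-1/3}\,\E G(n_k)\right)^{1/7}u_k^{6/7}\,.$$
As $u_k\le C\la_k$, we obtain $\E D_{n_k}\ge\E G(n_k)\ge c\la_kn_k^{1/3}$. Monotonicity covers all $n\ge N_0$. For smaller $n$, use $D_n\ge\eps\,\omega(1,1)$.
\end{pf}

\section{Proofs of Theorems \ref{thm:visits} and \ref{thm:tasep}}

\begin{pf}[Proof of Theorem \ref{thm:visits}]
We may assume that $k\le n$. Use case (II) with $\vartheta=\max\{1,n^{1/3}k^{-1/2}\}$, so that $n/\vartheta^3\ge k$. By \eqref{decay}, or by Lemma \ref{lem:two} if $n\le n_0$,
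$$\E G(n)\le Cn^{1/3}/\log k\,.$$
A path that is optimal under the charge $\vartheta$ per visit has unperturbed sum of weights between $T-G(n)$ and $T$. It makes at most $G(n)/\vartheta$ visits. So $T-T^{(k)}\le G(n)$ throughout the box, unless $G(n)>k\vartheta\ge\sqrt k\,n^{1/3}$. This exceptional event has probability at most $Ck^{-1/2}$. By Lemma \ref{lem:two} and the Cauchy--Schwarz inequality, it contributes at most $Cn^{1/3}k^{-1/4}$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:tasep}]
The initial configuration corresponds to a down-right boundary through the lower left corner of the cell $(1,1)$. The jump represented by a cell $v$ takes place at time $\sup_uT(u,v)$, where $u\le v$ ranges over the cells above the boundary. With the fast bond, $T$ is replaced by $T^\eps\le T$. Hence $N\le N^r$.

Let $n=\lceil t\rceil$. A staircase path just below the diagonal shows that $T^\eps((1,1),(n,n))>t$ with probability at least $1-Ce^{-ct}$. On this event, suppose that the jump $v$ takes place by time $s\le t$ in the process with the fast bond. Then paths from the boundary to $v$ can contain the cell $(i,i)$ only for $1\le i<n$. Cutting a geodesic at its first and last diagonal cells gives $T(u,v)\le T^\eps(u,v)+D_n$. So the same jump takes place by time $s+D_n$ in the homogeneous process.

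By Theorem \ref{thm:upper}, $D_n\le t^{1/3}/\sqrt{\log t}$ with probability tending to one. Johansson's theorem \cite{J}, applied at the times $t$ and $t+t^{1/3}/\sqrt{\log t}$, now gives the last statement.
\end{pf}

\end{document}
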